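\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\Leb}{\mathrm{Leb}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Multiparticle aggregation at the critical supercooling]{Multiparticle aggregation at the critical supercooling: scaling limits for general initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study one-dimensional multiparticle diffusion limited aggregation at density one, where its continuum counterpart, the supercooled Stefan problem, blows up instantly. We determine the scaling limit for general initial configurations whose rescaled mass deficit converges to a continuous function $f$. The particles follow a traveling wave of the Stefan problem. On the critical scale, the width $Y$ of the wave, as a function of the position $\xi$ of the front, solves $\dd Y=\dd f+\dd\xi/Y$. As a consequence, we prove the scaling limit conjectured by Elboim, Nam and Sly for i.i.d.\ initial data of mean one and finite variance, previously known for Poisson data. In particular, with one particle per site the aggregate has size $(1+o(1))\frac12(3t/2)^{2/3}$ at time $t$.
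\end{abstract}

\maketitle

\section{Introduction}

The mathematical description of freezing goes back to the work of \textsc{Stefan} in 1889. For a supercooled liquid in one space dimension it reads
\begin{equation}\label{eq:stefan}
\partial_tu=\frac12\partial_{xx}u\quad\text{for }x>\Lambda_t,\qquad u(t,\Lambda_t)=0,\qquad \dot\Lambda_t=\frac12\partial_xu(t,\Lambda_t),
\end{equation}
where $\Lambda$ is the front and $u\ge0$ is the supercooling, in units of the latent heat. It has been known since \textsc{Sherman} \cite{She} that the speed of the front can become infinite. \textsc{Delarue}, \textsc{Nadtochiy} and \textsc{Shkolnikov} \cite{DNS} proved, for a large class of data, that the solution continued past such blow-ups by minimal jumps is unique; see also \cite{Mun}. One of their motivations was the critical regime of multiparticle diffusion limited aggregation (MDLA), a lattice model whose formal continuum description is \eqref{eq:stefan}. This regime corresponds to $u(0,\cdot)\equiv1$, for which even the minimal jump at time zero is infinite. At the same time, \eqref{eq:stefan} has a whole family of traveling waves with $u(t,\infty)=1$,
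\begin{equation}\label{eq:wave}
u(t,x)=1-e^{-(x-\Lambda_t)/Y},\qquad \Lambda_t=\frac{t}{2Y},\qquad Y>0,
\end{equation}
and gives no preference to any of them. The purpose of this paper is to determine which wave the particle system follows.

\medskip

The model is the following. Let $\eta:\{1,2,\ldots\}\to\{0,1,\ldots\}$ have at most polynomial growth. Start $\eta(x)$ particles at each site $x$, and let their positions $X^i$ be independent continuous-time simple random walks on $\ZZ$ with total jump rate one. The front starts from $\Lambda_0=0$. Particle $i$ is \textit{active} at time $t$ if $X^i_s>\Lambda_s$ for all $s\le t$, and \textit{absorbed} otherwise. Whenever an active particle jumps from $\Lambda_{t-}+1$ to $\Lambda_{t-}$, the front advances by one. The other active particles at $\Lambda_{t-}+1$ are then absorbed without contributing to the growth, and we call them \textit{wasted}. Absorbed particles keep walking but have no further effect. We write $T_n$ for the time at which the front reaches $n$, $K_t$ for the number of particles wasted up to time $t$, and $A_t(k)$ for the number of active particles in $(\Lambda_t,\Lambda_t+k]$. The initial configuration is encoded by its mass deficit
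\begin{equation*}
F(x):=\sum_{y=1}^x\big(1-\eta(y)\big).
\end{equation*}

MDLA originates in the work of \textsc{Rosenstock} and \textsc{Marquardt} \cite{RM} and of \textsc{Voss} \cite{Vos}. For i.i.d.\ Poisson data, $\Lambda_t$ is of order $\sqrt t$ below density one \cite{KS} and of order $t$ above it \cite{Sly}. A heuristic argument for the order $t^{2/3}$ at density one was given in \cite{SR}. \textsc{Dembo} and \textsc{Tsai} \cite{DT} found the critical scaling limit of a mass-conserving variant, in which nothing is wasted, and deduced the upper bound $O(t^{2/3})$ for MDLA with i.i.d.\ data having an exponential moment. Related particle systems are studied in \cite{BFH} and \cite{PWZ}. \textsc{Elboim}, \textsc{Nam} and \textsc{Sly} \cite{ENS} then obtained the scaling limit of critical MDLA itself for Poisson data. Their multiscale analysis rests on an exact formula for the jump rate of the front, which is specific to the Poisson law. They conjectured \cite[Conjecture 1(3)]{ENS} that every other law of mean one and finite variance leads to an explicit limit that depends on the variance. To our knowledge, not even the exponent $2/3$ has been established for such data.

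\medskip

Our limit is described by a deterministic problem. Given $a\ge0$ and a continuous $f:[0,\infty)\to\mathbb{R}$ with $f(0)=0$, we look for a continuous $Y\ge0$ and a non-decreasing $\ell$ with $\ell(0)=0$ such that
\begin{equation}\label{eq:limit}
Y=f+\ell,\qquad \dd\ell\ge\frac{a}{Y}\,\dd\xi,\quad\text{with equality on }\{Y>0\}.
\end{equation}
Here $a/0:=\infty$ for $a>0$, and $0/0:=0$. This problem has exactly one solution (Lemma \ref{lem:limit}). The first main theorem makes no assumption on the microscopic structure of the data.

\begin{theorem}\label{thm1}
Let $L\to\infty$ along a sequence, and let $M=M(L)$ satisfy $M\ge L^{1+c}$ for some $c>0$ and $M/L^2\to a\in[0,\infty)$. Let $\eta^L$ be deterministic configurations with $\eta^L(x)\le(L+x)^C$ for some $C<\infty$, and suppose that
\begin{equation*}
L^{-1}F^L(\lfloor M\xi\rfloor)\to f(\xi)\quad\text{locally uniformly in }\xi\ge0,
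\end{equation*}
with $f$ continuous. Let $(Y,\ell)$ solve \eqref{eq:limit} and put $T(\xi):=T_{\lfloor M\xi\rfloor}$. Then, in probability and locally uniformly in $\xi,z\ge0$,
\begin{equation*}
\frac{T(\xi)}{ML}\to2\int_0^\xi Y(v)\,\dd v,\qquad
\frac{K_{T(\xi)}}{L}\to\ell(\xi),\qquad
\frac{A_{T(\xi)}(Lz)}{L}\to\int_0^z\big(1-e^{-v/Y(\xi)}\big)\,\dd v.
\end{equation*}
\end{theorem}

\begin{remark}
The first and third limits say that, when the front is at $M\xi$, the system looks like the wave \eqref{eq:wave} of width $LY(\xi)$. This width is also the mass missing ahead of the front, which is the initial deficit plus the wasted mass. The site next to the front carries on average $1/(LY)$ particles, and that many are wasted per step. This is the source of the term $a/Y$ in \eqref{eq:limit}, which has no counterpart in \eqref{eq:stefan}.
\end{remark}

\begin{remark}
Theorem \ref{thm1} distinguishes three regimes. If $F(x)=o(\sqrt x)$, then $M=L^2$ gives $f=0$ and $Y(\xi)=\sqrt{2\xi}$. The waste alone determines the motion, and $\Lambda_t/t^{2/3}\to\frac12(3/2)^{2/3}$ in probability. If $F(x)$ is of order $\sqrt x$, both terms of \eqref{eq:limit} matter. If the deficit on the scale $M$ is of order $L=M^\gamma$ with $\gamma\in(1/2,1)$, then $a=0$ and $Y(\xi)=f(\xi)-\min_{[0,\xi]}f$. Even then the limit generally differs from that of the mass-conserving model, for which $Y$ is replaced by $\max(f,0)$, see \cite{DT}.
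\end{remark}

The second main theorem proves \cite[Conjecture 1(3)]{ENS}.

\begin{theorem}\label{thm2}
Let $\eta(1),\eta(2),\ldots$ be i.i.d.\ with mean $1$ and variance $\sigma^2\in[0,\infty)$. Then, as $t\to\infty$,
\begin{equation*}
\big(t^{-2/3}\Lambda_{st}\big)_{s\ge0}\ \Longrightarrow\ \Big(\int_0^sZ_v\,\dd v\Big)_{s\ge0}
\end{equation*}
for the topology of locally uniform convergence. If $\sigma>0$, then $Z=(3\sigma V)^{-2/3}$, where $V$ is a Bessel process of dimension $\frac43(1+\sigma^{-2})$ started from $0$. If $\sigma=0$, then $Z_s=(12s)^{-1/3}$.
\end{theorem}

\begin{remark}
By It\^o's formula, $\dd Z=4(\sigma^2-1)Z^4\,\dd s+2\sigma Z^{5/2}\,\dd B$ while $Z$ is finite, which is the equation stated in \cite{ENS}. For $\sigma^2>2$ the speed $Z$ blows up at positive times, and Theorem \ref{thm2} holds across these blow-ups. We do not use \cite{ENS}, so the Poisson case also receives a new proof. We do not treat fixed densities other than one, discontinuous $f$ (as produced by heavy-tailed data), or higher dimensions.
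\end{remark}

We take two ideas from earlier work: the mass balance in terms of absorbed particles that keep walking, from \cite{DT}, and the description of the density by a backward random walk, from \cite{Sly}. The main new ingredient is the identity in Proposition \ref{prop:id}(b), which expresses the profile ahead of an \textit{arbitrary} front through the past values of the missing mass. Since waste can only increase the missing mass, the identity bounds the density near the front from above before anything is known about the amount of waste. This one-sided bound makes the system locally subcritical, and the rate of waste can then be computed by a perturbation argument.

\medskip

Section \ref{se:2} analyzes the boundary layer of a deterministic front. Section \ref{se:3} compares it with the particle system, by a concentration estimate that is uniform over all fronts. In Section \ref{se:4} we establish the regularity of the front and the rate of waste. The two theorems are deduced in Sections \ref{se:5} and \ref{se:6}.

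\medskip

\noindent\textbf{Notation.} Constants $C$ may change from line to line, and $L$ is always large. A quantity is \textit{negligible} if it is $O(L^{-p})$ for every $p$, and an event is negligible if its probability is. We write $x\lesssim y$ if $x\le(\log L)^Cy$. We fix $\epsilon\in(0,1/100]$ with $2\epsilon<c$ and set
\begin{equation*}
h:=L^{2+2\epsilon},\qquad N:=L^{1+2\epsilon}=o(M).
\end{equation*}
By $W$ we denote an auxiliary simple random walk of rate one started from $0$, with law $\rP$, and we let $g_t(x):=\rP(W_t=x)$. With $\nabla$ the discrete derivative, we use the standard bounds
\begin{equation}\label{eq:hk}
|\nabla^jg_t(x)|\le\frac{Ce^{-|x|/\sqrt{1+t}}}{(1+t)^{(j+1)/2}}\quad(j=0,1,2),\qquad
\rP\Big(\max_{s\le t}|W_s|\ge x\Big)\le Ce^{-x/\sqrt{1+t}}.
\end{equation}
They follow by shifting the contour in the Fourier formula for $g_t$, and from Doob's inequality.


\section{The boundary layer of a given front}\label{se:2}

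In this section $\Lambda$ is a deterministic right-continuous path with $\Lambda_0=0$ that increases by unit jumps, finitely many on the time interval considered. We set
\begin{equation*}
\begin{gathered}
\varrho(t,x):=\inf\{v\in[0,t]:\,x+W_v\le\Lambda_{t-v}\},\qquad w(t,x):=\rP(\varrho(t,x)\le t),\\
R(t,x):=\sum_{y>x}w(t,y),\qquad D_t:=R(t,\Lambda_t).
\end{gathered}
\end{equation*}
Let $\mu$ be the infinite measure on paths $X$ obtained by starting the walk from the counting measure on $\ZZ$. By the definition of $w$, and by time reversal,
\begin{equation}\label{eq:R}
R(t,x)=\rE\Big[\max_{v\le t}\,(\Lambda_{t-v}-x-W_v)^+\Big]=\mu\big(X_t>x,\ X_s\le\Lambda_s\text{ for some }s\le t\big).
\end{equation}
Thus $D_t$ is the mass missing ahead of the front in a medium of density one.

\subsection{Exact identities}

\begin{proposition}\label{prop:id}
The following hold for every such path $\Lambda$.
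\begin{enumerate}[(a)]
\item $D$ starts from $0$, is continuous and non-decreasing between the jumps of $\Lambda$, and drops by an amount in $[0,1]$ at each jump. Moreover, $D_t\le D_s+2\sqrt{t-s}$ for $s\le t$.
\item For $x\ge\Lambda_t$ and $\varrho=\varrho(t,x)$, we have $R(t,x)=\rE[D_{t-\varrho}\,;\,\varrho\le t]$.
\item If $D\le\bar D$ on $[0,t]$, then $0\le t-2\int_{(0,t]}D_{s-}\,\dd\Lambda_s\le2\bar D(\bar D+1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $w(t,x)=1$ for $x\le\Lambda_t$. Conditioning on the first jump of $W$ shows that, while $x>\Lambda_t$, the function $w(\cdot,x)$ is continuous and solves the discrete heat equation. We may sum this equation thanks to \eqref{eq:hk}. Hence, while $x\ge\Lambda_t$, the function $R(\cdot,x)$ is continuous and, away from the jump times,
\begin{equation}\label{eq:Rdot}
\partial_tR(t,x)=\tfrac12\big(w(t,x)-w(t,x+1)\big).
\end{equation}
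At a jump time, $D_{t-}-D_t=w(t-,\Lambda_t)$. This proves the first part of (a). Next, take $x=\Lambda_t$ in \eqref{eq:R} and split the maximum at $v=t-s$. This gives $D_t\le\rE[\max_{v\le t-s}|W_v|]+D_s$, and the second part follows from Doob's inequality.

Since $v\mapsto\Lambda_{t-v}$ is non-increasing and $W$ makes unit steps, $x+W_\varrho=\Lambda_{t-\varrho}$ almost surely on $\{\varrho\le t\}$. The times $v<\varrho$ do not contribute to the maximum in \eqref{eq:R}. By the strong Markov property, the conditional mean of that maximum at time $\varrho$ is $R(t-\varrho,\Lambda_{t-\varrho})=D_{t-\varrho}$. This is (b).

Finally, let $J_t:=\sum_{x\ge\Lambda_t}R(t,x)$. By \eqref{eq:Rdot}, $J$ grows at rate $1/2$ between jumps, and at a jump it loses its first term $D_{t-}$. So the middle expression in (c) equals $2J_t$. By (b), $J_t\le\bar D\sum_{x\ge\Lambda_t}w(t,x)=\bar D(1+D_t)$.
\end{proof}

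\subsection{Closeness to a traveling wave}
When $D$ is at most of order $L$, the profile at time $t$ only remembers the time interval
\begin{equation*}
I_t:=\{s\in[0,t]:\ t-s\le h,\ \Lambda_t-\Lambda_s\le N\}.
\end{equation*}

\begin{proposition}\label{prop:wave}
Fix $\bar y\ge1$. For $L$ large, depending only on $\bar y$ and $\epsilon$, the following hold whenever $t\le L^4$ and $D\le\bar yL$ on $[0,t]$.
\begin{enumerate}[(a)]
\item $\Lambda_t-\Lambda_s\ge L^{\epsilon/2}\sqrt{1+t-s}$ for all $s\in[0,t]\setminus I_t$.
\item $\mu\big(X_t>\Lambda_t,\ X_s\le\Lambda_s\text{ for some }s\in[0,t]\setminus I_t\big)\le L^{-2}$.
\item For all integers $k\ge0$,
\begin{equation*}
\inf_{s\in I_t}(D_s-D_t)-2\le R(t,\Lambda_t+k)-D_te^{-k/D_t}\le\sup_{s\in I_t}(D_s-D_t)+2.
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
If $t-s>h$, Proposition \ref{prop:id}(c) gives $\Lambda_t-\Lambda_s\ge(t-s)/(4\bar yL)\ge L^\epsilon\sqrt{t-s}/(4\bar y)$. If $t-s\le h$ and $s\notin I_t$, then $\Lambda_t-\Lambda_s>N=L^\epsilon\sqrt h$. This proves (a). By time reversal, the measure in (b) is at most
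\begin{equation*}
\sum_{k\ge1}\rP\big(W_v\le-k-L^{\epsilon/2}\sqrt{1+v}\ \text{ for some }v\le L^4\big).
\end{equation*}
Splitting the range of $1+v$ into dyadic blocks and using \eqref{eq:hk}, we see that this is negligible.

For (c), write $D=D_t$, $R_k=R(t,\Lambda_t+k)$ and $w_k=w(t,\Lambda_t+k)=R_{k-1}-R_k$. If $D=0$, we read $De^{-k/D}$ as $0$ and there is nothing to prove. Otherwise, Proposition \ref{prop:id}(b) gives, for $k\ge1$ and $\varrho=\varrho(t,\Lambda_t+k)$,
\begin{equation*}
(1+D)R_k-DR_{k-1}=R_k-Dw_k=\rE[D_{t-\varrho}-D\,;\,\varrho\le t]=:d_k.
\end{equation*}
Solving this recursion from $R_0=D$, we get
\begin{equation}\label{eq:recursion}
R_k=D\Big(\frac{D}{1+D}\Big)^k+\frac1{1+D}\sum_{j=1}^k\Big(\frac D{1+D}\Big)^{k-j}d_j.
\end{equation}
By (b), the events $\{t-\varrho\notin I_t\}$ contribute at most $\bar y/L$ to the last sum in total. The rest of $d_j$ lies between $w_j\inf_{I_t}(D_s-D)\le0$ and $w_j\sup_{I_t}(D_s-D)\ge0$, and $\sum_{j\ge1}w_j=D$. The first term in \eqref{eq:recursion} lies between $De^{-k/D}$ and $(1+D)e^{-k/(1+D)}$. These differ by at most one, because $D\mapsto De^{-k/D}$ is $1$-Lipschitz.
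\end{proof}


\section{Mass balance in the particle system}\label{se:3}

We now work under the assumptions of Theorem \ref{thm1} and drop the superscript $L$. The functions $R$ and $D$ are computed from the random front $\Lambda$. Our objective is to show that they describe the actual particle counts.

\subsection{Localization and concentration}
Fix $\bar\xi>0$, let $\bar y:=1+\max_{[0,\bar\xi+1]}Y$, and define
\begin{equation*}
\tau:=T_{\lceil\bar\xi M\rceil}\wedge\inf\{t:\,D_t\ge\bar yL\}.
\end{equation*}
By Proposition \ref{prop:id}, $D\le\bar yL$ on $[0,\tau]$, and $\tau\le t_*:=C_*ML$ for a constant $C_*$. By \eqref{eq:hk} and the growth assumption, outside a negligible event no particle starting beyond $(\bar\xi+1)M$ reaches $(\bar\xi+\frac12)M$ by time $t_*$. We may therefore replace $\eta(x)$ by $1$ for $x>(\bar\xi+1)M$. We also add one fictitious particle at each $x\le0$. These count as absorbed from time $0$ on and are not included in $K$. Accordingly, we set $F=0$ on the negative half-line, and we take $f$ to be zero on $(-\infty,0]$ and constant on $[\bar\xi+1,\infty)$. Then $|F|\le CL$ on $\ZZ$.

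Let $\bar F(t,x):=\rE[F(x+W_t)]$. As $\sqrt{t_*}=o(M)$ and $f$ is bounded and uniformly continuous,
\begin{equation}\label{eq:Fbar}
\bar F(t,x)=Lf(x/M)+o(L)\quad\text{uniformly in }t\le t_*,\ x\in\ZZ.
\end{equation}
Also, $|\nabla\bar F|\le CL/\sqrt t$ and $|\partial_t\bar F|\le CL/t$ by \eqref{eq:hk}. Consequently,
\begin{equation}\label{eq:osc}
|\bar F(s,y)-\bar F(t,x)|\le e_t\quad\text{for }(t-h)^+\le s\le t\le t_*,\ |x-y|\le N.
\end{equation}
Here $e_t:=L^{4/5}$ for $t\ge L^{5/2}$, and $e_t:=\bar e$ for $t<L^{5/2}$, where $\bar e=o(L)$ is a suitable deterministic sequence with $\bar e\ge L^{4/5}$.

The deficit of the freely moving particles at time $t$ is
\begin{equation*}
H(t,x):=F(x)+\#\{i:\,X_0^i\le x<X_t^i\}-\#\{i:\,X_t^i\le x<X_0^i\}.
\end{equation*}
It satisfies $H(t,x)-H(t,x-1)=1-\#\{i:X^i_t=x\}$ and $\EE H(t,x)=\bar F(t,x)$. Let $G(t,x)$ be the number of absorbed particles in $(x,\infty)$ at time $t$. For $x\ge0$, the number of non-fictitious particles in $(-\infty,x]$ equals $x-H(t,x)$ plus the number of fictitious ones in $(x,\infty)$. Exactly $\Lambda_t+K_t$ non-fictitious particles are absorbed, and they include all those in $(-\infty,\Lambda_t]$. Hence, as in \cite{DT},
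\begin{equation}\label{eq:balance}
G(t,\Lambda_t)=H(t,\Lambda_t)+K_t.
\end{equation}

To handle the dependence of $\Lambda$ on the particles, we test the free motion against all coarse fronts at once. A \textit{staircase event} is a set of paths of the form
\begin{equation*}
E=\Big\{X:\ X_t>x\ \text{ and }\ \min_{[s_l,t]}X\le z_l\ \text{ for some }l\in\{0,\ldots,m\}\Big\},
\end{equation*}
where $t\le t_*$, $m\le L^{1/3}$, $s_l\in[(t-h)^+,t]$, and $x\in[0,L^{5/2}]$, $z_l\in[-L^{5/2},x+L]$ are integers. We let $\Xi(E)$ be the number of particles whose path belongs to $E$.

\begin{lemma}\label{lem:good}
There is an event $\Omega_L$ with negligible complement on which the following hold.
\begin{enumerate}[(i)]
\item If $|X_0^i|\le L^3$, then $|X^i_t-X^i_s|\le L^{\epsilon/2}\sqrt{1+t-s}$ for all $s\le t\le t_*$. Every other particle stays within $|X_0^i|/2$ of its starting point until $t_*$.
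\item $|H(t,x)-\bar F(t,x)|\le L^{4/5}$ for all $t\le t_*$ and $0\le x\le L^{5/2}$.
\item $|\Xi(E)-\mu(E)|\le3e_t$ for all staircase events $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) follows from \eqref{eq:hk} and a union bound over particles and integer times. Moreover, outside a negligible event, the $O(L^3)$ particles with $|X_0^i|\le L^3$ make at most $L^\epsilon$ jumps in total in each cell of the time grid $L^{-10}\ZZ\cap[0,t_*+1]$. Moving the times that define $H(t,x)$ or $E$ to this grid thus changes $H(t,x)$, $\Xi(E)$ and their means by $o(L^{3/4})$. When we compare these variables with their means, we may therefore restrict to grid times.

The variable $H-\bar F$ is a sum of independent centered terms bounded by one, with total variance at most $C\sqrt{t_*}\le CL^{3/2}$. Bernstein's inequality and a union bound give (ii).

For (iii), let $s:=(t-h)^+$, and let $\phi(y)$ be the probability of $E$ for a walk located at $y$ at time $s$. A path in $E$ comes within distance $L$ of $x$ during $[s,t]$, so $\phi(y)\le Ce^{-|y-x|/\sqrt{1+h}}$. Both $\{X_t>x\}$ and $\{X_t>x\}\setminus E$ are increasing events. Hence $\phi$ is the difference of two non-decreasing $[0,1]$-valued functions, and its total variation is at most $2$. The mean number of particles at $(s,y)$ is $1-\bar F(s,y)+\bar F(s,y-1)$, so summation by parts gives
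\begin{equation*}
\mu(E)-\EE\,\Xi(E)=\sum_y\big(\bar F(s,y)-\bar F(t,x)\big)\big(\phi(y)-\phi(y+1)\big).
\end{equation*}
The terms with $|y-x|>N$ are negligible, and by \eqref{eq:osc} the absolute value of the sum is at most $2e_t+1$. In particular, $\EE\,\Xi(E)\le C\sqrt h\le CL^{1.01}$. By Bernstein's inequality, $\Xi(E)$ deviates from its mean by $L^{3/4}$ with probability at most $2\exp(-L^{0.49}/C)$. There are at most $\exp(CL^{1/3}\log L)$ staircase events with grid times, and (iii) follows.
\end{proof}

\subsection{Comparison with the boundary layer}
The mass of the traveling wave of width $D$ within distance $k$ of the front is
\begin{equation*}
\Psi_D(k):=\int_0^k\big(1-e^{-v/D}\big)\,\dd v=k-D+De^{-k/D},\qquad\text{and}\qquad 0\le\frac{k^2}{2D}-\Psi_D(k)\le\frac{k^3}{6D^2}.
\end{equation*}

\begin{proposition}\label{prop:balance}
On $\Omega_L$, uniformly in $t\le\tau$ and $0\le k\le N$,
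\begin{gather}
D_t=\bar F(t,\Lambda_t)+K_t+O(e_t)=Lf(\Lambda_t/M)+K_t+o(L),\label{eq:mass}\\
-\sup_{s\in I_t}(K_t-K_s)-Ce_{(t-h)^+}\le A_t(k)-\Psi_{D_t}(k)\le Ce_{(t-h)^+}.\label{eq:profile}
\end{gather}
\end{proposition}

\begin{proof}
\textit{First Step.} We claim that
\begin{equation}\label{eq:GR}
|G(t,x)-R(t,x)|\le4e_t,\qquad\Lambda_t\le x\le\Lambda_t+N.
\end{equation}
Let $b:=\lceil L^{3/4}\rceil$ and $m:=\lceil N/b\rceil$. For $l=0,\ldots,m$, put $z_l:=\Lambda_t-lb$ and $s_l:=\min\{s\ge(t-h)^+:\Lambda_s\ge z_l\}$. Let $E^-$ be the corresponding staircase event, and let $E^+$ be the one with the levels $z_l+b$. Every path in $E^-$ satisfies $X_s\le\Lambda_s$ for some $s\le t$. Conversely, a path with $X_t>x$ and $X_s\le\Lambda_s$ for some $s\in I_t$ lies in $E^+$, as one sees by choosing $l$ with $z_l\le\Lambda_s<z_l+b$. By Proposition \ref{prop:wave}(a) and Lemma \ref{lem:good}(i), no particle satisfies both $X^i_t>\Lambda_t$ and $X^i_s\le\Lambda_s$ for some $s\in[0,t]\setminus I_t$. Together with \eqref{eq:R} and Proposition \ref{prop:wave}(b), this gives
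\begin{equation*}
\Xi(E^-)\le G(t,x)\le\Xi(E^+),\qquad \mu(E^-)\le R(t,x)\le\mu(E^+)+1.
\end{equation*}
A shift by $-b$ preserves $\mu$ and turns $E^+$ into $E^-$ with $x-b$ in place of $x$. Hence $\mu(E^+)\le\mu(E^-)+b$, and \eqref{eq:GR} follows from Lemma \ref{lem:good}(iii).

\smallskip

\textit{Second Step.} We obtain \eqref{eq:mass} from \eqref{eq:balance}, \eqref{eq:GR}, Lemma \ref{lem:good}(ii) and \eqref{eq:Fbar}. For \eqref{eq:profile} we may take $k$ to be an integer. Subtracting the absorbed particles from all particles,
\begin{equation*}
\begin{split}
A_t(k)&=k-H(t,\Lambda_t+k)+H(t,\Lambda_t)-G(t,\Lambda_t)+G(t,\Lambda_t+k)\\
&=k-D_t+R(t,\Lambda_t+k)+O(e_t).
\end{split}
\end{equation*}
For $s\in I_t$, \eqref{eq:mass} and \eqref{eq:osc} give $D_s-D_t=-(K_t-K_s)+O(e_{(t-h)^+})$. Since $K$ is non-decreasing, Proposition \ref{prop:wave}(c) yields \eqref{eq:profile}.
\end{proof}

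The upper bound in \eqref{eq:profile} does not involve $K$, and this allows the next section to begin. We call the configuration at time $t$ \textit{$(\beta,r)$-sparse} if $A_t(k)\le\beta k^2$ for all real $k\ge r$.

\begin{corollary}\label{cor:balance}
The following hold on $\Omega_L$, for $L$ large in terms of the parameters involved.
\begin{enumerate}[(a)]
\item $K_\tau\le CL$, and the jumps of $K$ on $[0,\tau]$ are $o(L)$.
\item For $\gamma>0$, one can split $[0,\tau]$ into at most $C(\gamma)$ intervals, on each of which $D$ oscillates by at most $\gamma L$.
\item For every continuous $\phi$ on $[0,\bar y]$, uniformly in $s\le t\le\tau$,
\begin{equation*}
\int_s^t\phi(D_v/L)\,\dd v=2\int_{(s,t]}\phi(D_{v-}/L)\,D_{v-}\,\dd\Lambda_v+o(ML).
\end{equation*}
\item For $\delta>0$ there is $C_\delta\ge1$ such that, for every $\kappa>0$, the configuration is $(C_\delta/L,\kappa L)$-sparse at all times $t\le\tau$ with $D_t\ge\delta L$.
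\end{enumerate}
\end{corollary}

\begin{proof}
Items (a) and (b) follow from \eqref{eq:mass}, since the jumps of $D$ are at most one, $f$ is uniformly continuous, and $\Lambda/M$ and $K/L$ are monotone and bounded. The measures $\dd v$ and $2D_{v-}\,\dd\Lambda_v$ on $[0,\tau]$ have mass $O(ML)$. By Proposition \ref{prop:id}(c), they agree on every interval up to $O(L^2)=o(ML)$. So (c) follows from (b), with $\gamma$ arbitrarily small.

For $\kappa L\le k\le L$, \eqref{eq:profile} gives $A_t(k)\le k^2/(2\delta L)+o(L)\le k^2/(\delta L)$. For $L\le k\le L^{5/2}/2$ we have $A_t(k)\le k+CL$ by Lemma \ref{lem:good}(ii). For larger $k$ we have $A_t(k)\le C(L^3+k)$ by Lemma \ref{lem:good}(i). This proves (d).
\end{proof}


\section{Regularity of the front and the rate of waste}\label{se:4}

In Subsections \ref{subse:4.1} and \ref{subse:4.2} the process starts from an arbitrary deterministic configuration, with particles at sites $y_i\ge1$. The estimates are uniform over the configurations that satisfy the stated assumptions. If the configuration is $(\beta,r)$-sparse, then
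\begin{equation}\label{eq:expsum}
\sum_ie^{-y_i/k}\le C\beta k^2,\qquad k\ge r.
\end{equation}
We write $q_t(y,z):=g_t(y-z)-g_t(y+z)$ for the kernel of the walk killed at $0$, and $n_t:=A_t(1)$. The compensators of $\Lambda$ and $K$ have the densities $\frac12n_t$ and $\frac12n_t(n_t-1)$.

We also use the following \textit{removal principle}, which is immediate from the dynamics. Let $\Lambda'$ be the front obtained by deleting some of the particles. In the full system, these particles are all active at time $t$ if and only if they all stay to the right of $\Lambda'$ on $[0,t]$, and in that case $\Lambda=\Lambda'$ on $[0,t]$.

\subsection{Improvement of sparseness}\label{subse:4.1}
Set $\underline r:=\sqrt L\log L$.

\begin{lemma}\label{lem:step}
There is an absolute constant $C_0\ge2$ with the following property. Suppose that the initial configuration is $(\beta,r)$-sparse, where
\begin{equation}\label{eq:range}
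\beta\ge1/L,\qquad r\ge\underline r,\qquad C_0\beta r\le1/2.
\end{equation}
Fix $t\in[r^2/4,r^2]$. Then, outside a negligible event, $\Lambda_{r^2}+K_{r^2}\le C_0\beta r^2$, and the configuration at time $t$ is $(C_0\beta,\beta r^2\vee\underline r)$-sparse.
\end{lemma}

\begin{proof}
A sum of independent Bernoulli variables with mean at most $m$ exceeds $3m$ with probability at most $e^{-m}$. By \eqref{eq:hk} and \eqref{eq:expsum}, the number of free paths that visit $(-\infty,r]$ by time $r^2$ has mean at most $C\beta r^2$. As $\beta r^2\ge\log^2L$, this number is at most $C_1\beta r^2$ outside a negligible event, with $C_1$ absolute. If $C_0\ge C_1$, it is then at most $r/2$. Each step of the front uses up a particle, so the front cannot reach $\lfloor r\rfloor$. Hence all absorbed particles are among those just counted, and $\Lambda_{r^2}+K_{r^2}\le C_1\beta r^2$.

Let $k\ge\beta r^2\vee\underline r$ and $k':=(1+C_1)k$. On the above event, $A_t(k)$ is at most the number of free paths that stay positive and end in $[1,k']$ at time $t$. This number has mean at most $C\beta k^2$ by \eqref{eq:expsum}. Indeed, if $k'\le r$, we use $q_t(y,z)\le Czr^{-2}e^{-y/(2r)}$ for $z\le r$. If $k'>r$, we use $\rP(y+W_t\le k')\le Ce^{-y/(2k')}$. Apply the Bernoulli bound for $k=2^j(\beta r^2\vee\underline r)$, $j\ge0$, and sum over $j$. By the monotonicity of $A_t$, the claim follows for a large absolute $C_0$.
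\end{proof}

\begin{lemma}\label{lem:iterate}
Suppose that the initial configuration is $(\beta,r)$-sparse and \eqref{eq:range} holds. Fix $t\in[r^2/2,r^2]$. Then, outside a negligible event, the configuration at time $t$ is $(\beta\log^CL,\underline r)$-sparse, with $C$ absolute.
\end{lemma}

\begin{proof}
Put $\beta_j:=C_0^j\beta$, $r_0:=r$ and $r_{j+1}:=\beta_jr_j^2$. Let $n\ge1$ be the first index with $r_n\le\underline r$. The number $C_0\beta_jr_j$ is squared at each step, so it is at most $2^{-2^j}$, and $r_{j+1}\le2^{-2^j-1}r_j$. As $r\le L$, we get $n\le C\log\log L$ and $\sum_{j\ge1}r_j^2\le r^2/4$. Moreover, $(\beta_j,r_j)$ satisfies \eqref{eq:range} for $j<n$. Apply Lemma \ref{lem:step} over the time $t-\sum_{j=1}^{n-1}r_j^2$, and then, by the Markov property, over the successive durations $r_1^2,\ldots,r_{n-1}^2$. The configuration at time $t$ is then $(\beta_n,\underline r)$-sparse.
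\end{proof}

\subsection{The waste in a short time window}\label{subse:4.2}
From now on we fix
\begin{equation*}
r:=L^{0.95},\qquad\Theta:=r^2/4.
\end{equation*}
Over the time $r^2$, a front of speed about $1/L$ moves much less than a particle does. We may thus treat it as a perturbation of a fixed wall.

\begin{proposition}\label{prop:window}
Let the initial configuration be $(\beta,r)$-sparse with $1/L\le\beta\lesssim1/L$, and set $\widetilde K:=(K_{4\Theta}-K_{3\Theta})\wedge L^{0.91}$. Then $\EE\widetilde K\lesssim\Theta/L^2$. Suppose in addition that, for a fixed $\delta>0$ and some $D\in[\delta L,\bar yL]$,
\begin{equation}\label{eq:quadratic}
\Big|A_0(k)-\frac{k^2}{2D}\Big|\le L^{0.89},\qquad 0\le k\le L^{0.96}.
\end{equation}
Then $\EE\widetilde K=(1+o(1))\,\Theta/(2D^2)$.
\end{proposition}

\begin{proof}
\textit{First Step.} Let $K':=\int_{(3\Theta,4\Theta]}\bone_{\{\Lambda_{t-}<r\}}\,\dd K_t$. By Lemma \ref{lem:step}, $K'=\widetilde K$ outside a negligible event. Also, $K'$ is at most the number of free paths that visit $(-\infty,r+1]$ by time $r^2$, whose second moment is polynomially bounded in $L$. Hence $\EE\widetilde K-\EE K'$ is negligible.

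Let $\Lambda^{ij}$ be the front without the particles $i$ and $j$. Given $\Lambda^{ij}$, let $p^{ij}_t(y)$ be the probability that an independent walk from $y$ stays to the right of $\Lambda^{ij}$ on $[0,t]$ and ends at $\Lambda^{ij}_t+1$. By the removal principle,
\begin{equation}\label{eq:cavity}
\begin{split}
\EE K'&=\frac12\int_{3\Theta}^{4\Theta}\EE\big[n_t(n_t-1)\,;\,\Lambda_t<r\big]\,\dd t\\
&=\frac12\sum_{i\ne j}\int_{3\Theta}^{4\Theta}\EE\big[p^{ij}_t(y_i)\,p^{ij}_t(y_j)\,;\,\Lambda^{ij}_t<r\big]\,\dd t.
\end{split}
\end{equation}
When $\Lambda^{ij}_t<r$, both $p_t^{ij}(y)$ and $q_t(y,1)$ are at most $Ce^{-y/(2r)}$. So the pairs with $y_i\vee y_j>r\log^2L$ contribute a negligible amount, with either kernel. The number of remaining pairs is $\lesssim r^4/L^2$.

\smallskip

\textit{Second Step.} Deleting particles preserves sparseness. Apply Lemma \ref{lem:iterate} to the reduced system at the integer times in $[r^2/2,r^2]$, and then Lemma \ref{lem:step} on the scale $\underline r$. Outside a negligible event, $\Lambda^{ij}$ makes $\lesssim1$ steps in each subinterval of $[r^2/2+1,r^2]$ of length $L$, and $\Lambda^{ij}_{r^2}\lesssim r^2/L$. Consequently,
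\begin{equation}\label{eq:regular}
\Lambda^{ij}_t-\Lambda^{ij}_{t-v}\lesssim1+v/L,\qquad3\Theta\le t\le4\Theta,\quad0\le v\le t.
\end{equation}
Let $\alpha_t$ be the time elapsed since the last jump of $\Lambda^{ij}$, or since $0$ if there was none. On the above event, Lemma \ref{lem:kernel} below gives
\begin{equation*}
\sup_{y\ge1}\big|p^{ij}_t(y)-q_t(y,1)\big|\lesssim r^{-2}\big((1+\alpha_t)^{-1/2}+r/L\big),
\end{equation*}
while $q_t(y,1)\le Cr^{-2}$. There are $\lesssim r^2/L$ jumps, so the Cauchy--Schwarz inequality, applied to the gaps between them, gives $\int_0^{4\Theta}(1+\alpha_t)^{-1/2}\,\dd t\lesssim\Theta L^{-1/2}$. Replacing the expectations in \eqref{eq:cavity} by $q_t(y_i,1)q_t(y_j,1)$ therefore causes a total error $\lesssim\Theta L^{-2.05}$. The diagonal terms $i=j$ add $\lesssim\Theta/(r^2L)$. We conclude that
\begin{equation}\label{eq:static}
\EE\widetilde K=\frac12\int_{3\Theta}^{4\Theta}\Big(\sum_iq_t(y_i,1)\Big)^2\dd t+o(\Theta/L^2).
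\end{equation}

\smallskip

\textit{Third Step.} By \eqref{eq:hk} and \eqref{eq:expsum}, $\sum_iq_t(y_i,1)\le C\beta$, which proves the first claim. For the second, note that $\sum_{k\ge1}k\,q_t(k,1)=1$ by optional stopping. Summation by parts yields
\begin{equation*}
\sum_iq_t(y_i,1)-\frac1D=\sum_{k\ge1}\Big(A_0(k)-\frac{k(k+1)}{2D}\Big)\big(q_t(k,1)-q_t(k+1,1)\big).
\end{equation*}
The last factor is $O(r^{-3}e^{-k/(2r)})$. The terms with $k>L^{0.96}$ are negligible, and by \eqref{eq:quadratic} the others add up to $O(L^{0.89}r^{-2})=o(1/L)$. Inserting this into \eqref{eq:static} proves the second claim.
\end{proof}

\subsection{The waste on the macroscopic scale}
We return to the setting of Section \ref{se:3}. The next proposition determines the waste whenever the boundary layer has width of order $L$.

\begin{proposition}\label{prop:waste}
Fix $\delta>0$. Then
\begin{equation*}
\frac1L\sup\Big|K_t-K_s-\int_s^t\frac{\dd v}{2D_v^2}\Big|\to0\quad\text{in probability},
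\end{equation*}
where the supremum is over the intervals $[s,t]\subset[0,\tau]$ on which $D\ge\delta L$.
\end{proposition}

\begin{proof}
\textit{First Step.} Consider the windows $[j\Theta,(j+1)\Theta]$ with $j\le t_*/\Theta$, and put $t_j:=(j-3)\Theta$. Call $j$ \textit{relevant} if its window contains a time $v\le\tau$ with $D_v\ge\delta L$. Fix $\kappa\in(0,\delta/8]$ with $C_0C_{\delta/2}\kappa\le1/2$. By Proposition \ref{prop:id}(a), for relevant $j$ we have $t_j\ge\kappa^2L^2$, and $D\ge\delta L/2$ on $[t_j-\kappa^2L^2,t_j]$. On $\Omega_L$, the configuration at time $t_j-\kappa^2L^2$ is thus $(C_{\delta/2}/L,\kappa L)$-sparse, by Corollary \ref{cor:balance}(d).

We apply Lemma \ref{lem:iterate} at each deterministic time $t_j-\kappa^2L^2$, and Lemma \ref{lem:step} at each $t_j$, on the events that their hypotheses hold. By a union bound, outside a negligible event the following is true for all relevant $j$. The configuration at time $t_j$ is $(\beta,r)$-sparse, with a deterministic $\beta\lesssim1/L$, and $\Lambda+K$ increases by at most $L^{0.91}$ on $[t_j,t_j+4\Theta]$. By Proposition \ref{prop:id}(a), $D$ then stays within $2r=o(L)$ of $D_{t_j}$ on this interval.

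\smallskip

\textit{Second Step.} For $j\ge3$, let $\chi_j$ be the indicator that $t_j\le\tau$ and that the configuration at $t_j$ is $(\beta,r)$-sparse. Let $\widetilde K_j:=(K_{(j+1)\Theta}-K_{j\Theta})\wedge L^{0.91}$, and let $m_j$ be its conditional mean given the whole past at time $t_j$. By Proposition \ref{prop:window}, $\chi_jm_j\lesssim\Theta/L^2$. Along each residue class of $j$ modulo $4$, the variables $\chi_j(\widetilde K_j-m_j)$ are martingale differences. The sum of their second moments is $\lesssim L^{0.91}t_*/L^2\le CL^{1.91}$. By Doob's inequality,
\begin{equation}\label{eq:mart}
\frac1L\max_n\Big|\sum_{3\le j\le n}\chi_j(\widetilde K_j-m_j)\Big|\to0\quad\text{in probability}.
\end{equation}

\smallskip

\textit{Third Step.} Call a relevant $j$ \textit{exceptional} if $t_j<2L^{5/2}$ or $K_{t_j}-K_{t_j-h}>L^{4/5}$. On $\Omega_L$ we have $K_\tau\le CL$, so the exceptional windows have total length at most $C(L^{5/2}+hL^{1/5})\le CL^{5/2}$. Their contributions to $\sum\chi_jm_j$ and to $\int\dd v/D_v^2$ are $\lesssim L^{1/2}$. For every other relevant $j$, \eqref{eq:profile} shows that
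\begin{equation*}
A_{t_j}(k)=\Psi_{D_{t_j}}(k)+O(L^{4/5})=\frac{k^2}{2D_{t_j}}+O(L^{0.88}),\qquad k\le L^{0.96}.
\end{equation*}
Hence $m_j=(1+o(1))\int_{j\Theta}^{(j+1)\Theta}\dd v/(2D_v^2)$ uniformly, by Proposition \ref{prop:window} and the first step. These integrals add up to $O(t_*/L^2)=O(L)$. An interval $[s,t]$ as in the statement is covered by relevant windows, and the two at its ends contribute $O(L^{0.91})$. The claim now follows from \eqref{eq:mart}.
\end{proof}

When $a>0$, we must also exclude that $D/L$ stays near zero over a macroscopic distance. This needs no regularity, since a fast front necessarily wastes many particles.

\begin{proposition}\label{prop:thin}
Let $a>0$. There is a constant $C$ such that, for all $\delta>0$,
\begin{equation*}
\limsup_{L\to\infty}\frac1M\,\EE\,\#\{1\le n\le\Lambda_\tau:\ D_{T_n-}\le\delta L\}\le C\sqrt\delta.
\end{equation*}
\end{proposition}

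\begin{proof}
Let $\mathcal G_t$ be generated by the set of particles absorbed by time $t$ and by their paths on $[0,t]$. It determines $\Lambda$ and $D$ on $[0,t]$, and the event $\{t\le\tau\}$. On that event only finitely many non-fictitious particles are absorbed. Apply the removal principle to the complement of each possible absorbed set. It shows that, given $\mathcal G_t$, the active particles are independent walks conditioned to stay to the right of $\Lambda$. For an active $i$, put $\pi_i:=\PP(X^i_t=\Lambda_t+1\,|\,\mathcal G_t)$, and let $S_t:=\sum_i\pi_i$. Then
\begin{equation*}
\EE[n_t\,|\,\mathcal G_t]=S_t,\qquad\EE[n_t(n_t-1)\,|\,\mathcal G_t]=S_t^2-\sum_i\pi_i^2.
\end{equation*}
For $1\le t\le\tau$, Lemma \ref{lem:hazard} below gives $\pi_i\le CL^{1/4}/\sqrt t$, unless $X_0^i<\Lambda_t+1-L^{1/4}\sqrt t$. There are at most $CM$ active particles of the latter kind, and none on $\Omega_L$, by Lemma \ref{lem:good}(i). For $t<1$ we use $\pi_i\le1$. Thus, for $t\le\tau$,
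\begin{equation*}
\sum_i\pi_i^2\le\frac{CL^{1/4}}{\sqrt{1+t}}\,S_t+CM\bone_{\Omega_L^c}\le\frac12S_t^2+\frac{CL^{1/2}}{1+t}+CM\bone_{\Omega_L^c}.
\end{equation*}
We have $K_\tau\le CL$ on $\Omega_L$. In any case, $K_\tau$ is at most the number of free paths that visit $[1,\bar\xi M+1]$ by time $t_*$, whose second moment is polynomially bounded. Therefore
\begin{equation*}
\EE\int_0^\tau S_t^2\,\dd t\le4\,\EE K_\tau+CL^{1/2}\log L\le CL.
\end{equation*}
Next, use Corollary \ref{cor:balance}(c) with $\bone_{[0,\delta]}\le\phi\le\bone_{[0,2\delta]}$. The expected time before $\tau$ during which $D\le\delta L$ is at most $C\delta ML$ for large $L$. By the Cauchy--Schwarz inequality, the expected number of steps in the statement is
\begin{equation*}
\frac12\,\EE\int_0^\tau\bone_{\{D_t\le\delta L\}}\,S_t\,\dd t\le C\sqrt{\delta ML^2}.
\end{equation*}
Since $a>0$, we have $L^2\le CM$, and the claim follows.
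\end{proof}

\subsection{Proofs of auxiliary results}
In this subsection $\Lambda$ is deterministic, as in Section \ref{se:2}.

\begin{lemma}\label{lem:kernel}
Let $t\in[3\Theta,4\Theta]$. Suppose that $\nu(v):=\Lambda_t-\Lambda_{t-v}\le\lambda(1+v/L)$ for $v\le t$, where $1\le\lambda\lesssim1$, and that $\nu(v)=0$ for $v<\alpha$. Let $p_t(y)$ be the probability that a walk from $y$ stays to the right of $\Lambda$ on $[0,t]$ and ends at $\Lambda_t+1$. Then
\begin{equation*}
\sup_{y\ge1}|p_t(y)-q_t(y,1)|\lesssim r^{-2}\big((1+\alpha)^{-1/2}+r/L\big).
\end{equation*}
\end{lemma}

\begin{proof}
\textit{First Step.} For $z>0$, let $\zeta$ be the first time at which $z+W_v+\lambda v/L\le0$. We claim that
\begin{equation}\label{eq:ballot}
\Pi:=\sup_{v\le t}\sqrt v\,\rP(\zeta>v)\le C(1+z).
\end{equation}
Both $W_v^+$ and $\bone_{\{\zeta>v\}}$ are increasing functions of the increments of $W$. For $1\le v\le t$, Harris' inequality and optional stopping give
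\begin{equation*}
\frac{\sqrt v}{C}\,\rP(\zeta>v)\le\rE[W_v^+\,;\,\zeta>v]\le1+z+\frac\lambda L\,\rE[\zeta\wedge v]\le1+z+\frac{2\lambda r}{L}\,\Pi.
\end{equation*}
As $\lambda r/L\to0$, this proves \eqref{eq:ballot}.

\smallskip

\textit{Second Step.} By time reversal,
\begin{equation*}
p_t(y)=\rP\big(1+W_v>-\nu(v)\text{ for all }v\le t,\ \ 1+W_t=y-\Lambda_t\big).
\end{equation*}
The paths on which $1+W$ stays positive contribute $q_t((y-\Lambda_t)^+,1)$. By \eqref{eq:hk}, this differs from $q_t(y,1)$ by at most $C\Lambda_t/r^3\lesssim1/(rL)$.

On the other paths, $1+W$ first visits $0$ at some time $v\ge\alpha$. This time has density $\frac12q_v(1,1)\le C(1+v)^{-3/2}$. If $v\le t/4$, we apply \eqref{eq:ballot} with $z=\lambda(1+v/L)$ over the next $t/4$ units of time, and bound the free kernel over the remaining time by $C/r$. These paths contribute at most
\begin{equation*}
\frac{C\lambda}{r^2}\int_\alpha^t\frac{1+v/L}{(1+v)^{3/2}}\,\dd v\lesssim r^{-2}\big((1+\alpha)^{-1/2}+r/L\big).
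\end{equation*}
If $v>t/4$, we only require the rest of the path to stay above $-\Lambda_t$ and to end at $y-\Lambda_t$. This has probability $q_{t-v}(y,\Lambda_t)\le C\Lambda_t/(1+t-v)$. So these paths contribute at most $Cr^{-3}\Lambda_t\log L\lesssim1/(rL)$.
\end{proof}

The second lemma relies on the monotonicity of bridges in their endpoint, as does \cite[Lemma 3.8]{DNS}.

\begin{lemma}\label{lem:hazard}
Let $t\ge1$, $y\ge1$ and $z:=\Lambda_t+1-y\le L^{1/4}\sqrt t$. A walk from $y$, conditioned to stay to the right of $\Lambda$ on $[0,t]$, ends at $\Lambda_t+1$ with probability at most $e^4L^{1/4}/\sqrt t$.
\end{lemma}

\begin{proof}
Run two bridges from $y$ with different endpoints backward in time, independently until they meet and together afterwards. They remain ordered. Hence the probability that a bridge stays to the right of $\Lambda$ is non-decreasing in its endpoint, and the probability in question is at most $g_t(z)/\sum_{j\ge0}g_t(z+j)$. The kernel $g_t$ is symmetric and unimodal, and $g_t(x)-g_t(x+2)=2(x+1)g_t(x+1)/t$. So $g_t(x)\le(1+2(x+1)^+/t)\,g_t(x+1)$ for all $x$. It follows that $g_t(z+j)\ge e^{-4}g_t(z)$ for $0\le j\le L^{-1/4}\sqrt t$, which gives the bound.
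\end{proof}


\section{Proof of Theorem \ref{thm1}}\label{se:5}

\subsection{The limit problem}

\begin{lemma}\label{lem:limit}
Problem \eqref{eq:limit} has exactly one solution. Its restriction to $[0,\xi]$ is a measurable function of the restriction of $f$ to $[0,\xi]$.
\end{lemma}

\begin{proof}
Consider two solutions. On an interval where $Y^1>Y^2$, we have $\dd\ell^1=a\,\dd\xi/Y^1\le a\,\dd\xi/Y^2\le\dd\ell^2$. So $Y^1-Y^2$ cannot increase while it is positive, which proves uniqueness.

For $\delta>0$, let $Y^\delta$ solve $\dd Y^\delta=\dd f+a\,\dd\xi/Y^\delta$ with $Y^\delta(0)=\delta$ and Skorokhod reflection at $\delta$. It exists by Picard iteration, since the reflection map is Lipschitz and so is the drift on $[\delta,\infty)$. The preceding argument gives $0\le Y^\delta-Y^{\delta'}\le\delta-\delta'$ for $\delta'<\delta$. Hence $Y^\delta$ decreases uniformly to a continuous $Y\ge0$. The function $\ell:=Y-f$ is non-decreasing, and $\dd\ell\ge a\,\dd\xi/Y$ by monotone convergence. On a compact interval where $Y>0$ there is no reflection for small $\delta$, so equality holds there.
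\end{proof}

\subsection{Convergence}
Let $\xi_L:=\Lambda_\tau/M$ and, for $\xi\le\xi_L$, put $Y_L(\xi):=D_{T(\xi)}/L$ and $\ell_L(\xi):=K_{T(\xi)}/L$. Below, $o(1)$ denotes terms that tend to zero in probability, uniformly in $0\le\xi\le\xi'\le\xi_L$. By \eqref{eq:mass} and Proposition \ref{prop:id}(a), (c),
\begin{equation}\label{eq:5.1}
Y_L=f+\ell_L+o(1),\qquad\frac{T(\xi)}{ML}=2\int_0^\xi Y_L(v)\,\dd v+o(1).
\end{equation}
Fix $\delta>0$. If $Y_L\ge\delta$ on $[\xi,\xi']$, then $D\ge\delta L$ on $[T(\xi),T(\xi')]$, because $D$ does not decrease between steps. Proposition \ref{prop:waste} and Corollary \ref{cor:balance}(c), with $\phi(y)=(y\vee\delta)^{-2}$, then give
\begin{equation}\label{eq:5.2}
\ell_L(\xi')-\ell_L(\xi)=a\int_\xi^{\xi'}\frac{\dd v}{Y_L(v)}+o(1).
\end{equation}
By Corollary \ref{cor:balance}(b), the set $\{Y_L\ge2\delta\}$ is covered by a bounded number of disjoint intervals on which $Y_L\ge\delta$. Since $\ell_L$ is non-decreasing, we obtain for \textit{all} $\xi\le\xi'$ that
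\begin{equation}\label{eq:5.3}
\ell_L(\xi')-\ell_L(\xi)\ge a\int_\xi^{\xi'}\frac{\bone_{\{Y_L(v)\ge2\delta\}}}{Y_L(v)}\,\dd v-o(1).
\end{equation}

Fix $\gamma>0$ and work on $\Omega_L$. The difference $\ell_L-\ell$ starts from $0$, and its jumps are $o(1)$ by Corollary \ref{cor:balance}(a). If it exceeds $3\gamma$ at some $\xi'$, then there is an interval $[\xi,\xi']$ on which it is at least $\gamma$ and over which it increases by at least $\gamma$. On that interval $Y_L\ge Y+\gamma/2$. By \eqref{eq:5.2} with $\delta=\gamma/2$, and by \eqref{eq:limit},
\begin{equation*}
\ell_L(\xi')-\ell_L(\xi)\le\int_\xi^{\xi'}\frac{a}{Y(v)}\,\dd v+o(1)\le\ell(\xi')-\ell(\xi)+o(1).
\end{equation*}
So this case has probability tending to zero.

Similarly, if $\ell-\ell_L$ exceeds $3\gamma$, then it increases by at least $\gamma$ over an interval $[\xi,\xi']$ on which $Y\ge Y_L+\gamma/2$. There $\dd\ell=a\,\dd v/Y$, and \eqref{eq:5.3} yields, for any $\delta>0$,
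\begin{equation*}
\gamma\le\frac{2a}{\gamma}\,\Leb\{v\le\xi_L:\,Y_L(v)<2\delta\}+o(1).
\end{equation*}
For $a=0$, the probability of this tends to zero. For $a>0$, Proposition \ref{prop:thin} with $3\delta$ in place of $\delta$ bounds the upper limit of that probability by $C\sqrt\delta/\gamma^2$, and $\delta$ is arbitrary.

We have shown that $\ell_L-\ell\to0$ and $Y_L-Y\to0$ uniformly on $[0,\xi_L]$, in probability. By \eqref{eq:mass}, $D_\tau/L=Y(\xi_L)+o(1)\le\bar y-1+o(1)$. Hence $\tau=T_{\lceil\bar\xi M\rceil}$, and so $\xi_L\ge\bar\xi$, with probability tending to one. In view of \eqref{eq:5.1}, the first two limits of the theorem hold uniformly on $[0,\bar\xi]$.

Finally, since $\ell$ is continuous and $N=o(M)$, we have $L^{-1}\sup_{t\le\tau}\sup_{s\in I_t}(K_t-K_s)\to0$ in probability. By \eqref{eq:profile}, $A_{T(\xi)}(Lz)/L=\Psi_{Y_L(\xi)}(z)+o(1)$, locally uniformly in $z$. As $\Psi_D(z)$ is $1$-Lipschitz in $D$, the third limit follows. Since $\bar\xi$ was arbitrary, the proof is complete. \qed


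\section{Proof of Theorem \ref{thm2}}\label{se:6}

Take $L=t^{1/3}$ and $M=L^2$ along any sequence $t\to\infty$, so that $a=1$. By Donsker's theorem, $L^{-1}F(\lfloor L^2\,\cdot\,\rfloor)$ converges in law to $\sigma B$, where $B$ is a standard Brownian motion. By Markov's inequality, with probability tending to one we have $\eta(x)\le(L+x)^2$ for all $x$. Skorokhod's representation theorem thus lets us couple the initial configurations for different $L$ so that, almost surely, the assumptions of Theorem \ref{thm1} hold for large $L$ with $f=\sigma B$. Applying that theorem conditionally on the configurations, we find
\begin{equation}\label{eq:6.1}
L^{-3}\,T_{\lfloor L^2\xi\rfloor}\ \Longrightarrow\ \mathcal T(\xi):=2\int_0^\xi Y(v)\,\dd v
\end{equation}
locally uniformly, where $Y$ solves \eqref{eq:limit} with $f=\sigma B$ and $a=1$.

If $\sigma=0$, then $Y(\xi)=\sqrt{2\xi}$. If $\sigma>0$, recall that a Bessel process $\rho$ of dimension $d>1$ started from $0$ satisfies $\rho_\xi=B_\xi+\frac{d-1}2\int_0^\xi\dd v/\rho_v$ for a Brownian motion $B$ (see \cite[Chapter XI, Section 1]{RY}). For $d=1+2/\sigma^2$, the process $\sigma\rho$ therefore solves \eqref{eq:limit}. By Lemma \ref{lem:limit}, we may take $Y=\sigma\rho$.

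In both cases $Y>0$ almost everywhere, and $\mathcal T(\infty)=\infty$ by scaling. So $\mathcal T$ is a homeomorphism of $[0,\infty)$, and \eqref{eq:6.1} implies the locally uniform convergence of the inverse functions:
\begin{equation*}
t^{-2/3}\Lambda_{st}\ \Longrightarrow\ \mathcal T^{-1}(s)=\int_0^sZ_v\,\dd v,\qquad Z_v:=\frac1{2Y(\mathcal T^{-1}(v))}.
\end{equation*}
For $\sigma=0$ this gives $Z_s=(12s)^{-1/3}$. For $\sigma>0$, It\^o's formula yields
\begin{equation*}
\dd(Y^3)=3\sigma Y^2\,\dd B+3(1+\sigma^2)Y\,\dd\xi.
\end{equation*}
Define $V\ge0$ by $V_s^2:=\frac{8}{9\sigma^2}Y(\mathcal T^{-1}(s))^3$. Since $\dd s=2Y\,\dd\xi$, the process $V_s^2-\frac43(1+\sigma^{-2})s$ is a continuous local martingale with quadratic variation $4\int_0^sV_v^2\,\dd v$. Hence $V$ is a Bessel process of dimension $\frac43(1+\sigma^{-2})$ started from $0$, and $Z=(3\sigma V)^{-2/3}$. \qed

\bigskip

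\end{document}
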